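# Dynamic scaling and hyperscaling for critical SIR epidemics with long range infection in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider critical SIR epidemics on the 1-d lattice, where infections over a distance $x$ occur independently with probability of order $|x|^{-1-\sigma}$. Field theory and simulations suggest that the growth, spreading and survival exponents obey $z=(1+\eta)/\sigma$ and $\delta=(1-\sigma)z/2$. We prove both relations, as estimates that hold at every time up to constant factors and do not assume that the exponents exist. For all $0<\sigma<1$ we determine the density of immune sites in terms of their mean number $N(t)$, and show that all moments of the infection time across an interval are governed by one time scale. For $1/3<\sigma<1$, the whole range below the upper critical dimension, the survival probability is of order $N(t)^{-(1-\sigma)/2\sigma}$.

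## I. Introduction

An SIR epidemic with one seed and unit infective period explores a percolation cluster, one shell of graph distance per time step [1]. Its final state is thus described by static percolation. Its time evolution depends on graph distances, which are much harder to control.

We treat the following model on $\mathbb Z$, with $0<\sigma<1$:

- An active site $x$ tries to infect each other site $y$, independently, with probability $p(x,y)=1-\exp(-\beta|x-y|^{-1-\sigma})$.
- After one time step it becomes immune.

This is the analogue of Grassberger's model (A) [2] with a Poisson number of attempts per site. Equivalently, each edge $\{x,y\}$ is open with probability $p(x,y)$, and the sites active at time $t$ are those at graph distance $t$ from the seed. Throughout, $\beta$ has its critical value $\beta_c$.

The number of immune sites, their typical distance from the seed, and the survival probability are expected to behave as $t^{1+\eta}$, $t^z$ and $t^{-\delta}$. Field theory [3,4] predicts

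$$z=\frac{1+\eta}{\sigma},\qquad \delta=\frac{1-\sigma}{2}\,z,\tag{1}$$

the second relation only for $\sigma\ge1/3$. Grassberger [2] checked both numerically. He also obtained them heuristically, from a scaling ansatz for the density of immune sites and an argument about overlapping clusters.

Rigorous results on graph distances are available in the supercritical phase [5], for $\sigma=1$ with all nearest neighbour edges open [6], and in mean field situations [7]. For critical epidemics with $1/3<\sigma<1$, the static two-point function and cluster size distribution are known up to constants through the work of Bäumler and Berger [8] and Hutchcroft [9,10]. We know of no corresponding results for the time dependent quantities in (1). The present paper provides them, using the static estimates as input.

Section II states the results. The density of immune sites is treated in Sec. III, infection times in Sec. IV, and the survival probability in Sec. V. Section VI discusses consequences and open problems.

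## II. General features

Let $D$ be the graph distance, and $D_B$ the distance using only sites of $B$. The cluster of $x$ is $K(x)$, its cluster inside $B$ is $K_B(x)$, and $K=K(0)$. We define

$$R(x,t)=\mathbb P(D(0,x)\le t),\qquad N(t)=\sum_xR(x,t),\qquad P_{\rm surv}(t)=\mathbb P(\exists x:\ D(0,x)=t).$$

Up to a shift by one time step, these are the observables of [2]. We also set

$$\xi(t)=N(t)^{1/\sigma},\qquad T(r)=\min\{t\ge1:\ \xi(t)\ge r\},\qquad \Delta=\frac{1-\sigma}2 .$$

The signs $\lesssim$ and $\asymp$ denote bounds up to constants that depend only on $\sigma$ and on any indicated parameters.

**Theorem 1.** *For $0<\sigma<1$, $t\ge1$ and $x\neq0$, we have $N(2t)\asymp N(t)$ and*

$$R(x,t)\asymp |x|^{\sigma-1}\min\{1,\ (\xi(t)/|x|)^{2\sigma}\}.$$

**Theorem 2.** *For $0<\sigma<1$ we have $T(2r)\asymp T(r)$. If $q\geq1$ and $B$ is an interval of $r=2^n$ sites, then*

$$\sum_{y,y'\in B}\mathbb E\big[(1+D_B(y,y'))^q;\ D_B(y,y')<\infty\big]\asymp_q r^{1+\sigma}\,T(r)^q .$$

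**Theorem 3.** *For $1/3<\sigma<1$ and $t\ge1$,*

$$P_{\rm surv}(t)\asymp \xi(t)^{-\Delta}=N(t)^{-(1-\sigma)/2\sigma}.$$

Theorem 1 is the scaling ansatz of [2], up to constants. It gives $\sum_{x\ne0}R(x,t)\,|\ln(|x|/\xi(t))|\lesssim N(t)$, so the geometric mean distance of the immune sites from the seed is of order $\xi(t)$. Hence, for $1/3<\sigma<1$, if one of the exponents $\eta,z,\delta$ exists, then all three exist and satisfy (1).

We use three static facts. Let $\langle x\rangle=\max(|x|,1)$, and let $\tau(\cdot)$ be the probability that the listed sites lie in one cluster, with $\tau(x)=\tau(0,x)$. Then

$$\tau(x)\asymp\langle x\rangle^{\sigma-1}=\langle x\rangle^{-2\Delta},\tag{2}$$

$$\tau(x,y,u)\lesssim\big(\langle x-y\rangle\langle y-u\rangle\langle u-x\rangle\big)^{-\Delta},\tag{3}$$

$$\mathbb P(|K|\ge n)\asymp n^{-\Delta/(1-\Delta)}\qquad(1/3<\sigma<1).\tag{4}$$

Equation (2) is Theorem 1.4 of [9], and it shows that $N(t)\to\infty$. Equation (3) follows from (2) and Gladkov's inequality $\tau(x,y,u)^2\le8\,\tau(x,y)\tau(y,u)\tau(u,x)$ [11], applied in finite subgraphs. Equation (4) is Theorem II.1.1 of [10]; it is needed only in Sec. V.

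We also use Reimer's form [12] of the BK inequality: the probability that several events have disjoint witnesses is at most the product of their probabilities. A lower bound on $D_B$ is witnessed by the set of all closed edges in $B$. This set is disjoint from every open path.

Let $\Lambda_k=\{-k,\dots,k\}$. For an interval $B$ of $r$ sites and $y\in B$, let $h(y)\ge1$ be the distance from $y$ to the complement of $B$. Then $\sum_{u\notin B}p(y,u)\asymp h(y)^{-\sigma}$. For $0<b,b'<1$ we have the elementary bounds

$$\sum_{|y|\le r}\langle y\rangle^{-b}\langle x-y\rangle^{-b'}\lesssim\begin{cases}r^{1-b-b'}&b+b'<1,\\ 1&b+b'=1,\ |x|\ge r,\\ \langle x\rangle^{1-b-b'}&b+b'>1.\end{cases}\tag{5}$$

Together with (3), they give

$$\sum_{y,y'\in B}\tau(u,y,y')\lesssim r^{2-3\Delta}\qquad(u\in B).\tag{6}$$

## III. The density of immune sites for $0<\sigma<1$

Theorem 1 is the analogue in time of Hutchcroft's estimate on the slightly subcritical two-point function [9]. We prove it with the same tools: the boundary sum of [13], and averaging over boxes as in [8]. Define

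$$N_k(t)=\sum_y\mathbb P(D_{\Lambda_k}(0,y)\le t),\qquad \varphi_k(t)=\sum_{y\in\Lambda_k,\,v\notin\Lambda_k}\mathbb P(D_{\Lambda_k}(0,y)\le t)\,p(y,v).$$

By (2) and (5), $\varphi_k(\infty):=\sup_t\varphi_k(t)\lesssim1$. Since $\sum_{i\le r}i^{-\sigma}\lesssim r^{1-\sigma}$, averaging over $k$ shows that for every integer $r\ge1$

$$\varphi_k(t)\lesssim r^{-\sigma}N_r(t)\quad\text{for some }k\in[r/2,r].\tag{7}$$

Cut a path starting from $v_0$ at the edge by which it first leaves $v_0+\Lambda_k$. Repeat from the endpoint $v_1$ of this edge, and so on. We call the resulting parts *$k$-pieces*. Applying this to geodesics, the BK inequality gives $N(t)\lesssim k^\sigma\sum_j\varphi_k(t)^j$. If $N_r(t)/r^\sigma$ is small, (7) therefore implies $N(t)\lesssim r^\sigma$. So there is $c_1>0$ with

$$N_r(t)\gtrsim r^\sigma\qquad\text{for }1\le r\le c_1\xi(t).\tag{8}$$

**Doubling.** By (7) we can choose $k\asymp\xi(t)$ with $\varphi_k(t)\le1/2$. A geodesic of length at most $2t$ has at most one $k$-piece longer than $t$. Thus

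$$N(2t)\lesssim k^\sigma\sum_{j\ge0}\big(2^{-j}+j\,2^{1-j}\varphi_k(\infty)\big)\lesssim N(t).$$

It follows that $\xi(T(r))\asymp r$, and that $\xi(t')/\xi(t)\lesssim(t'/t)^{1/\kappa}$ for $t'\ge t\ge1$, with some $\kappa>0$. Hence

$$T(r')\gtrsim(r'/r)^\kappa\,T(r)\qquad(r'\ge r\ge1).\tag{9}$$

**Upper bound.** We have $R\le\tau$, which suffices for $|x|\lesssim\xi(t)$. Put $F(r)=\sup_{|x|\ge r}R(x,t)$. For $r$ above a large multiple of $\xi(t)$, choose $k\in[r/2,r]$ with $\varphi_k(t)\le1/8$. If $|x|\ge4r$, then

$$R(x,t)\le\sum_{y\in\Lambda_k,\,v\notin\Lambda_k}\mathbb P(D_{\Lambda_k}(0,y)\le t)\,p(y,v)\,R(x-v,t).$$

In each term either $|x-v|\ge2r$ or $|y-v|\ge r$. Therefore

$$F(4r)\le\tfrac18F(2r)+CN(t)^2r^{-1-\sigma}.$$

For $r\asymp\xi(t)$, (2) gives $F(2r)\lesssim N(t)^2r^{-1-\sigma}$. Since $2^{1+\sigma}/8\le1/2$, this bound extends by induction to all larger $r$.

**Lower bound.** Let $r=\lfloor\min(|x|/3,c_1\xi(t))\rfloor$, and assume $r\ge1$. Let $Y$ count the sites with $D_{\Lambda_r}(0,y)\le t$, and define $Y'$ in the same way around $x$. These variables are independent, with $\mathbb EY\gtrsim r^\sigma$ by (8) and $\mathbb EY^2\lesssim r^{2-3\Delta}$ by (6).

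An edge joins the two sets with conditional probability at least $1-e^{-W}$, where $W=\beta YY'(2|x|)^{-1-\sigma}$. We have

$$\mathbb EW^2\lesssim r^{1+3\sigma}|x|^{-2-2\sigma}\lesssim r^{2\sigma}|x|^{-1-\sigma}\lesssim\mathbb EW.$$

Using $1-e^{-W}\ge cW-c^2W^2/2$ with a small $c$, we obtain $R(x,2t+1)\gtrsim r^{2\sigma}|x|^{-1-\sigma}$. Doubling lets us replace $2t+1$ by $t$. When $|x|$ or $t$ is bounded, $R(x,t)\ge p(0,x)$ suffices. This proves Theorem 1. ∎

## IV. Infection times for $0<\sigma<1$

So far we know that a positive fraction of the connections on scale $r$ are made within a time of order $T(r)$. We must still exclude that others take much longer. We first show that slow connections are rare, and then turn this qualitative statement into moment bounds.

### A. Slow connections are rare

Let $B$ be an interval of $r$ sites. For $A\subset B$ and $\Gamma\subset\mathbb Z$, put

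$$S(A)=\sum_{a\in A}h(a)^{\Delta-1},\qquad J(A,\Gamma)=\beta\sum_{a\in A,\ u\in\Gamma\setminus B}|a-u|^{-1-\sigma}.$$

**Lemma 1.** *Let $v$ be at distance $s\ge r$ from $B$, and $x$ at distance at least $2s$ from $B$. Then:*

*(a) The probability that some open self-avoiding path from $v$ to $x$ meets $B$ is $\lesssim(r/s)^{1-\sigma}\tau(v,x)$.*

*(b) $\mathbb E[J(A,K(v));\ v\leftrightarrow x]\lesssim S(A)(r/s)^\Delta\tau(v,x)$.*

*(c) $\sum_{u,u'}J(A,u)J(A,u')\tau(u,u')\lesssim S(A)^2$.*

*Proof.* If $a\in B$, $0<b<1$, and $y$ is at distance $d\ge r$ from $B$, then

$$\sum_{u\notin B}|a-u|^{-1-\sigma}\langle u-y\rangle^{-b}\lesssim h(a)^{-\sigma}d^{-b}.\tag{10}$$

To see this, split the sum according to whether $|u-y|\ge d/2$.

(a) Consider the last edge by which the path leaves $B$. The probability is at most $\sum_{a\in B,u\notin B}\tau(v,a)p(a,u)\tau(u,x)$. Now use (10), $\sum_ah(a)^{-\sigma}\lesssim r^{1-\sigma}$, and $\mathrm{dist}(x,B)\ge|x-v|/2$.

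(b) By (3), $\tau(v,x,u)\lesssim\tau(v,x)(\langle u-v\rangle^{-\Delta}+\langle u-x\rangle^{-\Delta})$. Apply (10) and $h(a)^{-\sigma}\le h(a)^{\Delta-1}r^\Delta$.

(c) The kernel $\tau$ is positive semidefinite, so by the triangle inequality it suffices to treat $A=\{a\}$. With $h=h(a)$, we have $\sum_{|u'-a|\ge h}|u'-a|^{-1-\sigma}\tau(u,u')\lesssim h^{-1}$ uniformly in $u$. Summing over $u$ gives $h^{-1-\sigma}=S(A)^2$. ∎

**Lemma 2.** *For each $\varepsilon>0$ there is $M\geq1$ such that, for all $r$ and all $t\ge T(Mr)$,*

$$\sum_{y,y'\in B}\mathbb P(t<D_B(y,y')<\infty)\le\varepsilon r^{1+\sigma}.$$

The idea is that a slow connection can be inserted, as an unavoidable part of a long path, at each scale between $r$ and $\xi(t)$. Different scales give disjoint events, so there cannot be many of them.

*Proof.* Suppose the inequality fails. We show that $\xi(t)\le C_\varepsilon r$.

Call an edge *long* if its length is at least $r$. The open pivotal edges of a connection are crossed in the same order and direction by all self-avoiding paths. Let $E(v,x)$ be the event that $v\leftrightarrow x$ and that no long pivotal edge of this connection starts within graph distance $t$ of $v$.

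*Step 1: $\mathbb P(E(0,x))\ge c_\varepsilon\tau(x)$ for all sufficiently large $|x|$.*

By (6),

$$\sum_{y,y'\in B}\mathbb E[S(K_B(y));\,y\leftrightarrow y']\lesssim r^{2-3\Delta}\sum_ah(a)^{\Delta-1}\lesssim r^{1+\sigma}.$$

By Markov's inequality we can thus translate $B$ so that $0\in B$ and $A=K_B(0)$ satisfies

$$\mathbb E\big[\#\{y'\in A:\ D_B(0,y')>t\};\ S(A)\le C/\varepsilon\big]\ge\tfrac12\varepsilon r^\sigma.\tag{11}$$

Condition on $A$ and on the edges inside $B$ that touch $A$. The configuration $G'$ on $\mathbb Z\setminus A$ is then unconditioned, and so are the edges from $A$ to the complement of $B$. Let $\Gamma_x$ be the cluster of $x$ in $G'$.

Take $y'\in A$ with $D_B(0,y')>t$, and $v$ at a distance between $M_0r$ and $2M_0r$ from $B$. Let $H(y',v)$ be the event that $\{y',v\}$ is the only open edge between $A$ and $\Gamma_x$, and that no other cluster of $G'$ has two open edges to $A$. These events are disjoint.

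On $H(y',v)$ no self-avoiding path can leave $A$ and return, so $D(0,y')>t$. Every self-avoiding path from $0$ to $x$ stays in $A$, where no edge is long, until it crosses $\{y',v\}$. Hence $E(0,x)$ occurs.

Given $G'$, the numbers of edges from $A$ to its clusters $\Gamma$ are independent, and dominated by Poisson variables with means $J(A,\Gamma)$. Since $e^{-J}(1+J)\ge e^{-J^2/2}$,

$$\mathbb P(H(y',v)\mid G')\ge p(y',v)\,\mathbf 1(v\in\Gamma_x)\,e^{-W},\qquad W=J(A,\Gamma_x)+\tfrac12\sum_{\Gamma\ne\Gamma_x}J(A,\Gamma)^2 .$$

Let $U$ be the event that $v\leftrightarrow x$ in $\mathbb Z\setminus B$. For a large constant $M_0$, Lemma 1(a) gives $\mathbb P(U)\ge\tau(v,x)/2$. Parts (b) and (c), with the BK inequality for the second term of $W$, give $\mathbb E[W\mid U]\lesssim S(A)+S(A)^2$.

By Jensen's inequality, $H(y',v)$ has conditional probability at least $c_\varepsilon r^{-1-\sigma}\tau(x)$ whenever $S(A)\le C/\varepsilon$. Summing over $v$ and $y'$ and using (11) completes Step 1.

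*Step 2: counting scales.*

Let $\ell=2^jr\le c_1\xi(t)$ with $j\ge0$. Now take $A=K_{\Lambda_\ell}(0)$, with $h,S,J$ defined relative to $\Lambda_\ell$. By (3) and (5),

$$\sum_{y\in\Lambda_\ell}\mathbb E[S(A);\,0\leftrightarrow y]\lesssim\ell^\sigma\sum_ah(a)^{\Delta-1}\langle a\rangle^{-\Delta}\lesssim\ell^\sigma .$$

Together with (8) this gives, for a large constant $C$,

$$\mathbb E\big[\#\{y:\ D_{\Lambda_\ell}(0,y)\le t\};\ S(A)\le C\big]\gtrsim\ell^\sigma .\tag{12}$$

Condition as before, on a set $A$ with $S(A)\le C$. Take $y$ as in (12), $v\in[M_1\ell,2M_1\ell)$, and $x$ very far away. Consider the event that $E(v,x)$ holds in $G'$ and that $\{y,v\}$ is the only open edge from $A$ to $\Gamma_x$.

Deleting $A$ from a configuration preserves $E(v,x)$, unless some self-avoiding path from $v$ to $x$ meets $\Lambda_\ell$. By Lemma 1(a,b) and $e^{-J}\ge1-J$, our event therefore has conditional probability at least

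$$p(y,v)\Big[\mathbb P(E(v,x))-C\big(M_1^{\sigma-1}+M_1^{-\Delta}\big)\tau(v,x)\Big].$$

By Step 1 this is at least $\frac12c_\varepsilon\,p(y,v)\tau(v,x)$, once $M_1=M_1(\varepsilon)$ is large.

On this event, $\{y,v\}$ is the *last* long pivotal edge for $0\leftrightarrow x$ that starts within graph distance $t$ of $0$. That edge is determined by the configuration, so the events for different $(y,v)$ are disjoint. This includes different scales $\ell$, whose ranges of $v$ do not overlap.

By (12), each scale contributes at least $c'_\varepsilon\tau(x)$ to $\mathbb P(0\leftrightarrow x)=\tau(x)$. So there are at most $1/c'_\varepsilon$ scales, and $\xi(t)\le C_\varepsilon r$. ∎

### B. Moments

We now use a recursion over scales. Arguments of this general type were used for $\sigma=1$ in [6], and for planar critical models in [14]. Here the recursion must be written for unnormalized connection weights, and these have to be enhanced near the ends of an interval.

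Fix $\gamma\in(\sigma,(1+\sigma)/2)$. On an interval $B$ of $r$ sites put $w=(r/h)^\gamma$ and $g=(r/h)^{\gamma-\sigma}$. Define

$$m_q(r)^q=r^{-1-\sigma}\sum_{y,y'\in B}w(y)w(y')\,\mathbb E\big[(1+D_B(y,y'))^q;\ D_B(y,y')<\infty\big].$$

Let $I$ consist of $L$ blocks of $r$ sites. From now on $h,w,g$ refer to the block containing their argument, and $w_I\le Lw$ is the weight of $I$ itself. Regard $\tau$ as a matrix on $I$. Let $\Pi(y,y')=p(y,y')$ if $y,y'$ lie in different blocks, and $\Pi(y,y')=0$ otherwise.

For blocks $B,B'$ that are $j\ge1$ steps apart,

$$\tau(w\mathbf 1_B)\lesssim r^\sigma g\ \text{ on }I,\qquad \Pi(g\mathbf 1_B)\lesssim r^{-\sigma}j^{-1-\sigma}w\ \text{ on }B'.\tag{13}$$

The first bound is the last case of (5), applied at each end of $B$. The second follows from $\sum_Bg\lesssim r$, except for the half of $B$ that is adjacent to $B'$ when $j=1$. There one uses $\sum_{i\ge1}(n+i)^{-1-\sigma}i^{\sigma-\gamma}\lesssim n^{-\gamma}$.

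Put $Q=\Pi+\Pi\tau\Pi$, and let $U$ be a union of at most three blocks. Since $j^{-1-\sigma}$ is summable, (13) yields

$$\Pi g\lesssim r^{-\sigma}w,\qquad \Pi\tau w\lesssim Lw,\qquad Q\big(\mathbf 1_U\,\tau(w\mathbf 1_U)\big)\lesssim w,\tag{14}$$

with constants independent of $L$.

By (13) and $2\gamma-\sigma<1$, the measure defining $m_q$ has bounded total mass. This remains true if $\gamma$ is slightly increased. Hölder's inequality then shows that Lemma 2 also holds with the weights $w(y)w(y')$. Splitting according to whether $D_B\le T(Mr)$, we find for each $\varepsilon>0$ an $M$ such that

$$m_1(r)\le C\,T(Mr)+\varepsilon\,m_q(r)\qquad(q\ge2).\tag{15}$$

**Lemma 3.** *For integers $q,L\ge2$,*

$$m_q(Lr)^q\le C_qL^5\,m_q(r)^q+C_{q,L}\,m_q(r)^{q-1}m_1(r).$$

*Proof.* Take a geodesic in $I$ from $x$ to $x'$, and cut it at all edges between different blocks. Let $X_i$ be the number of sites in the $i$-th segment, so that $1+D_I(x,x')=\sum_iX_i$. A segment from $y$ to $y'$ in a block $B$ is a geodesic in $B$, so its $X_i$ equals $1+D_B(y,y')$.

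Expand $(\sum_iX_i)^q$. Each term selects at most $q$ distinct segments, and each selection arises from at most $q^q$ terms. Let $i$ be a longest selected segment.

- The term is *near* if all selected segments lie in the block of $i$ or its two neighbours. We bound it by $X_i^q$ and mark $i$.
- Otherwise the term is *far*. Some selected segment $j$ then lies in a block not adjacent to that of $i$. We bound the term by $X_i^{q-1}X_j$ and mark $i$ and $j$.

Sum over the endpoints of the selected segments and over the edges by which they are entered and left, and apply Reimer's inequality. The value of $D_B$ for a marked segment is witnessed by the segment and all closed edges of its block. Two marked segments lie in different blocks, so all witnesses are disjoint.

In the resulting product, an unmarked selected segment contributes $\tau$, and the link between two successive selected segments contributes $Q$. Each end of the geodesic, summed with weight $w_I$, contributes $w_I+\Pi\tau w_I\lesssim L^2w$.

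For near terms, apply the last bound in (14) repeatedly from both ends. This leaves a weight $C_qL^2w$ at each endpoint of the marked segment. There are $L$ choices of its block, so near terms give at most $C_qL^5r^{1+\sigma}m_q(r)^q$.

For far terms, the two outer parts are bounded by $C_{q,L}w$. The kernel between the marked segments is a sum of at most $2^q$ alternating products $\Pi\tau\Pi\cdots\Pi$, each with at most $4q$ factors. It connects sites at distance at least $r$, so some factor covers a distance of at least $r/4q$. That factor is at most $C_qr^{-1-\sigma}$ if it is $\Pi$, and at most $C_qr^{\sigma-1}$ if it is $\tau$.

By (14), the factors on each side of it sum to at most $C_{q,L}w$ in the first case, and $C_{q,L}r^{-\sigma}w$ in the second. In both cases the kernel is at most $C_{q,L}r^{-1-\sigma}w(\cdot)w(\cdot)$. Far terms thus give at most $C_{q,L}r^{1+\sigma}m_{q-1}(r)^{q-1}m_1(r)$. Finally, $m_{q-1}\lesssim m_q$ by Hölder's inequality. ∎

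**Proof of Theorem 2.** The important feature of Lemma 3 is that the power $L^5$ does not depend on $q$. Fix an integer $q>5/\kappa$, $q\ge2$. By (9), we can choose a power of two $L$ such that

$$C_qL^5+1\le\tfrac12\big(T(Lr)/T(r)\big)^q\quad\text{for all }r\ge1.$$

Now use (15), with $\varepsilon$ small in terms of $q$ and $L$. By Young's inequality,

$$m_q(Lr)^q\le(C_qL^5+1)\,m_q(r)^q+C\,T(Mr)^q .$$

The numbers $a_n=m_q(L^n)^q/T(ML^n)^q$ therefore satisfy $a_{n+1}\le a_n/2+C$, and so they are bounded. Lemma 3 with $L=2$ gives $m_q(2r)\lesssim_q m_q(r)$. Hence $m_q(r)\lesssim_q T(Mr)$ for all dyadic $r$. Smaller $q$ follow by Hölder's inequality.

Conversely, let $\bar m_q\le m_q$ be defined without the weights. Letting $t\to\infty$ in (8) shows that $B$ contains $\gtrsim r^{1+\sigma}$ internally connected pairs on average. By Markov's inequality, at least half of them have $D_B\le C\bar m_q(r)$. Thus $N(C\bar m_q(r))\gtrsim r^\sigma$, that is, $T(c_2r)\lesssim\bar m_q(r)$ for some $c_2>0$ and all large $r$.

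Combining the bounds, for every fixed $j$ and large dyadic $r$,

$$T(c_22^jr)\lesssim m_q(2^jr)\lesssim_{j} m_q(r)\lesssim T(Mr).$$

Choosing $j$ with $c_22^j\ge4M$ proves $T(2r)\lesssim T(r)$. It follows that $\bar m_q(r)\asymp_q T(r)$. ∎

## V. The survival probability for $1/3<\sigma<1$

**Lower bound.** Let $r$ be a large multiple of $\xi(t)$, and let $Y$ count the sites $x\in\Lambda_r$ with $t<D(0,x)<\infty$. By (2), $\mathbb EY\ge cr^\sigma-N(t)\gtrsim r^\sigma$. By (6), $\mathbb EY^2\lesssim r^{2-3\Delta}$. Hence

$$P_{\rm surv}(t)\ge\mathbb P(Y>0)\gtrsim r^{2\sigma-2+3\Delta}=r^{-\Delta}.$$

**Upper bound.** By (4), a cluster has more than $V(r)=r^{1-\Delta}$ sites with probability of order $r^{-\Delta}$. We must show that smaller clusters rarely survive much longer than $T(r)$.

We use nested ghost fields, in the sense of [15]. Let $U_x$ be independent and uniform on $[0,1]$. For dyadic $\rho$ put $G_\rho=\{x:U_x\le1/V(\rho)\}$, so that $G_1=\mathbb Z$. By (4),

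$$\mathbb E\min(|K|,V(\rho))\lesssim\rho^\sigma,\qquad\mathbb P(K\cap G_\rho\ne\emptyset)\lesssim\rho^{-\Delta}.\tag{16}$$

Call $x\in G_\rho$ *$(\rho,s)$-bad* if no site of $G_{2\rho}$ lies within graph distance $s$ of $x$, while some site of $G_\rho\cap K(x)$ lies at graph distance greater than $s$.

**Lemma 4.** *For every $q$ there is $\lambda_q$ such that, for $\lambda\ge\lambda_q$ and $s=\lambda T(\rho)$,*

$$\mathbb P(0\text{ is }(\rho,s)\text{-bad})\lesssim_q\rho^{-1}\lambda^{-q}.$$

*Proof.* Condition on $0\in G_\rho$, which has probability $\rho^{\Delta-1}$. We must bound the conditional probability by $C_q\rho^{-\Delta}\lambda^{-q}$. Let $k=M_2\rho$, where $M_2$ is a large power of two.

We explore $K$ in generations, starting from the root $0$. When a root $v$ is processed, its *node* is the cluster of $v$ in $v+\Lambda_k$, after removal of all earlier nodes. The node is empty if $v$ lies in an earlier one. The endpoints of the open edges from this node to unexplored sites outside $v+\Lambda_k$ become roots of the next generation. Unexplored sites, and the edges between them, remain unconditioned.

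Call a node *clean* if it misses $G_{2\rho}$. With $\theta=1/V(2\rho)$, a node of $n$ sites is clean with probability at most $(1-\theta)^{n-1}$. Moreover, $n(1-\theta)^{n-1}\le\min(n,1/\theta)$.

We bound the expected number of children of a node, counted only if the node is clean. For $\zeta\le1/2$, sites with $h\le\zeta k$ contribute $\lesssim\zeta^{1-\sigma}$, by (2). The remaining sites contribute $\lesssim(\zeta k)^{-\sigma}\rho^\sigma$, by (16). Choosing first $\zeta$ and then $M_2$, we make the sum at most $1/2$, whatever the past of the exploration.

Let $m=\lceil q\log_2\lambda\rceil$. If $0$ is bad, one of the following occurs:

(i) All nodes of generations below $m$ are clean, and a root of generation $m$ is connected to $G_\rho$ outside these nodes.

(ii) A node of generation below $m$ contains a site $x'\in G_\rho$ with $D(0,x')>s$.

Indeed, a node that is not clean provides a site as in (ii). If all are clean and (ii) fails, the distant site of $G_\rho\cap K$ is still unexplored, and (i) holds.

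By (16) and the bound on children, (i) has probability $\lesssim2^{-m}\rho^{-\Delta}\le\lambda^{-q}\rho^{-\Delta}$.

In case (ii), a self-avoiding path with at most $m$ $k$-pieces joins $0$ to $x'$. By the triangle inequality, the endpoints of some piece have graph distance greater than $s'=s/m-1$. For large $\lambda$ we have $s'\ge\sqrt\lambda\,T(\rho)$. Put

$$f(y)=\mathbb P\big(0\leftrightarrow y\text{ in }\Lambda_k,\ D_{\Lambda_{4k}}(0,y)>s'\big).$$

An interval $B$ of $4k$ sites contains $2k$ sites $v$ with $v+\Lambda_k\subset B\subset v+\Lambda_{4k}$. Theorem 2 and Markov's inequality therefore give, for every $q'$,

$$k^{-\sigma}\sum_yf(y)\lesssim_{q'}\lambda^{-q'},\qquad\sum_{y\in\Lambda_k,\,u\notin\Lambda_k}f(y)\,p(y,u)\lesssim_{q'}\lambda^{-q'}.$$

The second bound follows from the first, with a larger $q'$, by splitting at $h=\zeta k$ as above and taking $\zeta$ to be a negative power of $\lambda$.

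Now apply Reimer's inequality to the pieces. The slow piece is controlled by these two bounds. Any other piece, together with its exit edge, contributes at most $\varphi_k(\infty)\le C$. The final piece must end in $G_\rho$, which gives a factor of order $k^\sigma/V(\rho)\asymp\rho^{-\Delta}$.

So (ii) has probability $\lesssim_{q'} m^2C^m\lambda^{-q'}\rho^{-\Delta}$. Since $m^2C^m$ is bounded by a fixed power of $\lambda$, a large $q'$ finishes the proof. ∎

Fix a dyadic $r$. For dyadic $\rho<r$, put $s_\rho=M_3T(r)(\rho/r)^{\kappa/2}$. Then $\sum_\rho s_\rho\lesssim T(r)$, and (9) gives $s_\rho/T(\rho)\gtrsim M_3(r/\rho)^{\kappa/2}$. For a large constant $M_3$, Lemma 4 applies with $q=4/\kappa$. By translation invariance,

$$\begin{aligned}\mathbb P\big(|K|\le V(r),\ K\text{ contains a }(\rho,s_\rho)\text{-bad site}\big)&\le\mathbb E\big[|K|;\ |K|\le V(r),\ 0\text{ is bad}\big]\\&\lesssim V(r)\,\rho^{-1}(\rho/r)^2=r^{-\Delta}\,\rho/r .\end{aligned}$$

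Sum over $\rho$, and use (4) and (16). Outside an event of probability $\lesssim r^{-\Delta}$, the cluster $K$ misses $G_r$ and contains no bad site at any level $\rho<r$.

Assume this, and let $\rho^*<r$ be the largest level with $K\cap G_{\rho^*}\ne\emptyset$. For $\rho<\rho^*$, each $x\in K\cap G_\rho$ has a site of $G_{2\rho}$ within distance $s_\rho$. Otherwise all of $K\cap G_\rho$ would be that close, since $x$ is not bad, and this set meets $G_{2\rho}$. At level $\rho^*$, any two sites of $K\cap G_{\rho^*}$ are within distance $s_{\rho^*}$.

Starting from $G_1=\mathbb Z$ and moving up through the levels, we see that $K$ has graph diameter at most $2\sum_\rho s_\rho\le C_3T(r)$. Therefore $P_{\rm surv}(t)\lesssim r^{-\Delta}$ for $t>C_3T(r)$.

For large $t$, take the largest dyadic $r\le\xi(\lfloor t/2C_3\rfloor)$. By doubling, $r\asymp\xi(t)$. Bounded $t$ only affect the constant. This proves Theorem 3. ∎

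## VI. Discussion and Conclusions

We have shown that the single function $N(t)$ determines, up to constants:

(i) the spatial profile and the radius of a critical epidemic, for $0<\sigma<1$;

(ii) all moments of the infection time across an interval, for $0<\sigma<1$;

(iii) the survival probability, for $1/3<\sigma<1$.

Theorem 3 also turns two standard one-sided bounds into two-sided ones.

First, $N(t)\ge t+1$. Indeed, if $n(t)$ is the mean number of active sites, then $N(t+t')\le N(t-1)+n(t)N(t')$. So $n(t)<1$ would make $N$ bounded.

Second, $P_{\rm surv}(t)\gtrsim1/t$. At $\beta=\beta_c(1+1/t)$ the cluster is infinite with probability $\gtrsim1/t$ [15]. A geodesic of length $t$ survives the thinning back to $\beta_c$ with probability at least $1/e$, and it then remains a geodesic.

For $1/3<\sigma<1$ we therefore have

$$t\lesssim N(t)\lesssim t^{2\sigma/(1-\sigma)},\qquad t^{-1}\lesssim P_{\rm surv}(t)\lesssim t^{-(1-\sigma)/2\sigma}.$$

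In particular, the upper and lower exponents tend to the mean field values $\eta=0$ and $\delta=1$ as $\sigma\searrow1/3$. The two standard bounds also show that Theorem 3 is false for every $\sigma<1/3$, where $(1-\sigma)/2\sigma>1$. Only the marginal value $\sigma=1/3$ is left undecided.

At the other end of the range, it was conjectured in [2] that $\delta\approx1-\sigma$ as $\sigma\to1$. By (1), this is equivalent to $\eta\to1$. If instead $\eta$ tends to the value $1.42$ measured in [2] at $\sigma=1$, the slope is about $1.21$.

Several problems remain open. We have not proved that $\ln N(t)/\ln t$ converges, nor that the rescaled profile tends to a limiting function. We control the number of active sites only through its sum $N(t)$. Finally, the static input and Reimer's inequality both rely on independent infections, so the variant of [2] with a nearly fixed number of attempts per site is not covered.

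## References

[1] P. Grassberger, Math. Biosci. **63**, 157 (1983).

[2] P. Grassberger, *SIR epidemics with long range infection in one dimension*, arXiv:1212.5396.

[3] H. K. Janssen, K. Oerding, F. van Wijland and H. J. Hilhorst, *Lévy-flight spreading of epidemic processes leading to percolating clusters*, arXiv:cond-mat/9807155.

[4] F. Linder, J. Tran-Gia, S. R. Dahmen and H. Hinrichsen, *Long-range epidemic spreading with immunization*, arXiv:0802.1028.

[5] M. Biskup, Ann. Probab. **32**, 2938 (2004); M. Biskup and J. Lin, *Sharp asymptotic for the chemical distance in long-range percolation*, arXiv:1705.10380.

[6] J. Ding and A. Sly, *Distances in critical long range percolation*, arXiv:1303.3995; J. Bäumler, *Distances in $1/|x-y|^{2d}$ percolation models for all dimensions*, arXiv:2208.04800.

[7] G. Kozma and A. Nachmias, Invent. Math. **178**, 635 (2009).

[8] J. Bäumler and N. Berger, *Isoperimetric lower bounds for critical exponents for long-range percolation*, Ann. Inst. H. Poincaré Probab. Stat. **60** (2024).

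[9] T. Hutchcroft, *Pointwise two-point function estimates and a non-perturbative proof of mean-field critical behaviour for long-range percolation*, arXiv:2404.07276.

[10] T. Hutchcroft, *Critical long-range percolation II: Low effective dimension*, arXiv:2508.18808.

[11] N. Gladkov, *Percolation inequalities and decision trees*, arXiv:2408.08457, Theorem 1.1.

[12] D. Reimer, Combin. Probab. Comput. **9**, 27 (2000).

[13] H. Duminil-Copin and V. Tassion, Commun. Math. Phys. **343**, 725 (2016).

[14] V. Ambrosio, J. Miller and Y. Yuan, *Tightness of approximations to metrics on non-simple conformal loop ensemble gaskets*, preprint; I. Đanković, M. Markering, J. Miller and Y. Yuan, *The scaling limit of random walk and the intrinsic metric on planar critical percolation*, arXiv:2604.14122.

[15] M. Aizenman and D. J. Barsky, Commun. Math. Phys. **108**, 489 (1987).
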